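\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}

\newcommand{\xT}{\mathbb{T}}
\newcommand{\xR}{\mathbb{R}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\ds}{\,\mathrm{d}s}
\newcommand{\dA}{\,\mathrm{d}y\,\mathrm{d}x}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}

\title{A breaking criterion for gravity waves on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
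We give a sufficient condition on the initial data for a periodic two-dimensional gravity wave on deep water to break, in the sense that its free surface ceases to be a smooth graph in finite time. The condition requires that the kinetic energy exceed a universal multiple of $gL^2$, where $L$ is a length determined by the wavelength and by the sup norms of the data. It applies to the full Euler equations and involves no assumption of symmetry, sign or steepness. In particular, every initial state with a nonzero velocity field breaks once this field is multiplied by a large enough constant. The proof combines two virial identities with a Hamilton--Jacobi inequality. We show that the energy passes into thin vertical jets, and that these jets cannot fall back smoothly.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the breaking of water waves. The problem is to recognize, from the initial data, that the free surface will not remain a smooth graph for all time. For model equations, such criteria go back to Seliger~\cite{Seliger}; see also Constantin and Escher~\cite{CE} and Hur~\cite{Hur}. For the nonlinear Schr\"odinger equation and for compressible fluids, the arguments of Glassey~\cite{Glassey} and Sideris~\cite{Sideris85} give blow-up for large classes of data, described by a few integral quantities.

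Much less is known for the incompressible Euler equations with a free surface. On the real line, small localized waves exist globally (Ionescu and Pusateri~\cite{IP}, Alazard and Delort~\cite{AD}). In the other direction, Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez~\cite{Turning} proved that some graphs turn over, and self-intersections were obtained in~\cite{Splash,CS}. In these works one prescribes the state at the critical time and solves the equations backward for a short time. This produces examples, but no test that can be applied to given data. The blow-up results of Agrawal~\cite{Agrawal} and of C\'ordoba, Enciso and Grubic~\cite{CEG} start from surfaces which already have singular points.

Integral identities have also been used in this context. Zhou~\cite{Zhou} proposed a blow-up criterion of this kind for a different boundary value problem. Sideris~\cite{Sideris14} and Alazard and Zuily~\cite{AZ} proved lower bounds on the growth of solutions when gravity is absent or destabilizing; these bounds are compatible with global existence. For ordinary gravity waves on deep water, it was not known, as far as we are aware, whether a flat surface set in motion by a strong sinusoidal velocity field must break. Numerical computations by Longuet-Higgins and Dommermuth~\cite{LHD} indicate that energetic standing waves break through the fall of vertical jets.

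Our main result is that every periodic wave on deep water breaks if it is launched fast enough, whatever its shape. Along the way we obtain two results of independent interest. The first describes the conversion of the energy into vertical jets, and the second bounds the depth of the troughs. None of our estimates depends on the slope of the free surface.

\subsection{The equations}

Let $\lambda>0$ and $\xT=\xR/\lambda\mathbb{Z}$. Throughout the paper, \emph{the measure $\mathrm{d}x$ on $\xT$ is normalized so that $\int_\xT\mathrm{d}x=1$}. Areas and energies are thus taken per unit of horizontal length. At time $t$ the fluid domain and the free surface are
$$
\Omega(t)=\{(x,y)\in\xT\times\xR : y<\eta(t,x)\},\qquad
\Sigma(t)=\{(x,y)\in\xT\times\xR : y=\eta(t,x)\}.
$$
The velocity is $(u,v)=\nabla\phi$, where $\nabla=(\partial_x,\partial_y)$. The potential $\phi$ is periodic in $x$, and $\nabla\phi\in L^2(\Omega(t))$. Denoting by $P$ the pressure and by $g>0$ the acceleration of gravity, the equations are
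\begin{equation}\label{WW}
\left\{
\begin{aligned}
&\Delta\phi=0,\qquad \partial_t\phi+\tfrac12|\nabla\phi|^2+P+gy=0 &&\text{in }\Omega(t),\\
&\partial_t\eta=v-u\,\partial_x\eta,\qquad P=0 &&\text{on }\Sigma(t).
\end{aligned}
\right.
\end{equation}
The state of the fluid is determined by $\eta$ and by $\psi(t,x)=\phi(t,x,\eta(t,x))$. We write $(\eta_0,\psi_0)$ for the initial data. The kinetic and potential energies are
$$
E_k(t)=\frac12\iint_{\Omega(t)}|\nabla\phi|^2\dA,\qquad E_p(t)=\frac g2\int_\xT\eta^2\dx,
$$
and their sum $E=E_k+E_p$ is constant.

\begin{defi}
A regular solution on a time interval $I$ is a solution of \eqref{WW} such that $(\eta,\psi)\in C^0(I;H^r(\xT)\times H^r(\xT))$ for some $r>5/2$, and $\int_\xT\eta\dx=0$.
\end{defi}

\begin{rema}
$i)$ Smooth data generate a regular solution for a short time; see Wu~\cite{Wu97} and Alazard, Burq and Zuily~\cite{ABZ}. The mean of $\eta$ is conserved, so the last condition only fixes the origin of the vertical axis.

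$ii)$ For a regular solution, elliptic regularity implies that $\phi$ and $\nabla\phi$ are $C^1$ in $(t,x,y)$ up to the free surface. The fluid particles therefore define an area preserving flow, and a particle which lies on the free surface at one time does so at all times. We call it a \emph{surface particle}.
\end{rema}

\subsection{Breaking theorem}

Our main result is the following criterion.

\begin{theo}[Wave breaking]\label{T:main}
There is an absolute constant $C_0$ with the following property. Let $g>0$ and $\lambda>0$. Assume that, for some length $L\ge\lambda$, the initial data satisfy
\begin{equation}\label{H1}
\|\eta_0\|_{L^\infty}\le L,\qquad \|\psi_0\|_{L^\infty}^2\le L\,E_k(0),
\end{equation}
and
\begin{equation}\label{H2}
E_k(0)\ge C_0\,gL^2 .
\end{equation}
Then there is no regular solution on $[0,+\infty)$ with initial data $(\eta_0,\psi_0)$.
\end{theo}

Condition \eqref{H1} holds for $L$ large as soon as $E_k(0)>0$, and it is unchanged when $\psi_0$ is multiplied by a constant. This gives at once the next statement.

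\begin{coro}[Every profile breaks]\label{C:main}
Let $g>0$ and $\eta_0,\psi_0\in C^\infty(\xT)$, where $\eta_0$ has mean zero and $\psi_0$ is not constant. There exists $A_0$ such that, for all real $A$ with $|A|\ge A_0$, the maximal regular solution with initial data $(\eta_0,A\psi_0)$ has a finite lifespan.
\end{coro}

\begin{rema}
$i)$ For $\eta_0=0$ and $\psi_0=A\cos(kx)$ one has $E_k(0)=kA^2/4$, and one can take $L=\lambda=2\pi/k$. The wave breaks as soon as $k^3A^2\ge16\pi^2C_0\,g$.

$ii)$ The theorem is false if $C_0$ is too small, since Stokes waves (see \cite{Toland}) are global regular solutions with $E_k>0$. In this sense \eqref{H2} is optimal up to the value of the constant. The value given by the proof is very large.

$iii)$ The proof is by contradiction. It does not tell whether the surface overturns or loses its regularity first, and it gives no bound on the lifespan in terms of the data. It uses in an essential way that the flow is two-dimensional, that the depth is infinite and that $g\neq0$.
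\end{rema}

\subsection{Jets and troughs}

Take $L$ as the unit of length and $(E_k(0)/L)^{1/2}$ as the unit of velocity. This preserves \eqref{WW} and replaces $g$ by $gL^2/E_k(0)$. We may therefore assume, \emph{in the rest of the paper}, that
\begin{equation}\label{N}
\lambda\le1,\qquad |\eta_0|\le1,\qquad|\psi_0|\le1,\qquad E_k(0)=1,\qquad 0<g\le\tfrac13 .
\end{equation}
We have to prove that no global regular solution exists when $g$ is smaller than an absolute constant.

\begin{nota}
The letter $C$ denotes absolute constants, and $\|\cdot\|$ is the norm of $L^2(\Omega(t))$. We set $a_\pm=\max(\pm a,0)$ and $D_t=\partial_t+u\partial_x+v\partial_y$. The depth of the lowest trough is
$$
b(t)=-\min_{x\in\xT}\eta(t,x)\ge0 .
$$
\end{nota}

By \eqref{N} we have $2\le 2E\le2+g$. Hence, at all times,
\begin{equation}\label{energy}
\|u\|^2+\|v\|^2\le 2+g\le4,\qquad \|\eta\|_{L^2(\xT)}\le2g^{-1/2}.
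\end{equation}

For $t>0$ we introduce
\begin{equation}\label{defq}
q(t,y)=\frac{y-1}{t}+\frac{gt}{2},\qquad Z(t)=\iint_{\Omega(t)}q_+^2\dA .
\end{equation}
Thus $q(t,y)$ is the vertical speed with which a projectile must leave the height $1$ at time $0$ in order to be at the height $y$ at time $t$. The next result states that, when gravity is weak, almost all the energy is converted into vertical ballistic motion.

\begin{prop}[Formation of jets]\label{P:jets}
Set $t_1=g^{-1/2}$, and consider a regular solution on $[0,t_1]$ satisfying \eqref{N}. Then
$$
|Z(t_1)-2|+\|u(t_1)\|^2\le C\big(\log(1/g)\big)^{-1/3}.
$$
\end{prop}

The energy gives no control on $b(t)$, since a thin crack costs almost nothing. We shall see that the hydrostatic pressure rules out deep cracks.

\begin{prop}[Depth of the troughs]\label{P:trough}
Let $t\ge g^{-3/4}$, and consider a regular solution on $[0,t]$ satisfying \eqref{N}. Then $b(t)\le Ct^{2/3}$.
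\end{prop}

These results lead to a contradiction as follows. Since the pressure is nonnegative, the increment of $\phi$ along any path contained in the fluid is at most the action of this path. A jet contains paths which start below the troughs, rise and fall freely, and end below the troughs. If the jet moves slowly in the horizontal direction, these paths have a large negative action. But below the troughs the potential hardly varies.

\subsection{Plan of the paper}

Section~\ref{S:pressure} contains the pointwise inequalities which follow from the sign of the pressure. Proposition~\ref{P:jets} is proved in Section~\ref{S:jets}. In Section~\ref{S:horizontal} we establish a localized virial identity in the horizontal variable and deduce Proposition~\ref{P:trough}. Theorem~\ref{T:main} is proved in Section~\ref{S:proof}. The appendix collects elementary bounds on the potential at large depth.

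\section{Consequences of the sign of the pressure}\label{S:pressure}

We shall use Euler's equations and the transport formula,
\begin{equation}\label{Euler}
D_tu=-\partial_xP,\qquad D_tv=-\partial_yP-g,\qquad \ddt\iint_{\Omega(t)}f\dA=\iint_{\Omega(t)}D_tf\dA .
\end{equation}
The last identity is applied only to $C^1$ functions $f$ which vanish at large depth.

\subsection{A monotone quantity}

The first statement below is classical (see \cite{Wu99,Sideris14,LP}). The third is a one-sided bound in the spirit of Oleinik's inequality for Burgers' equation.

\begin{lemm}\label{L:mono}
$i)$ One has $P\ge0$ in $\Omega(t)$.

$ii)$ The height $y(t)$ of a surface particle satisfies $y''\ge-g$. Consequently,
\begin{equation}\label{chord}
y(s)\le\Big(1-\frac st\Big)y(0)+\frac st\,y(t)+\frac g2s(t-s)\qquad\text{for }0\le s\le t .
\end{equation}

$iii)$ For $t>0$, the function $w=v+gt-q$ is nonnegative in $\Omega(t)$, and $D_tq=w/t$. In particular, $q$ is nondecreasing along every particle path.
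\end{lemm}

\begin{proof}
$i)$ Bernoulli's equation gives $\Delta P=-|\nabla^2\phi|^2\le0$. It also gives $P\to+\infty$ as $y\to-\infty$, because $\partial_t\phi$ and $\nabla\phi$ are bounded. Since $P=0$ on $\Sigma(t)$, the minimum principle applies.

$ii)$ The fluid lies below a graph, so $i)$ implies that $\partial_yP\le0$ on $\Sigma(t)$. Hence $y''\ge-g$ by \eqref{Euler}. Inequality \eqref{chord} expresses the convexity of $y(s)+gs^2/2$.

$iii)$ The identity $D_tq=w/t$ follows from \eqref{defq}. Along a surface particle,
$$
tw=ty'(t)+\frac{gt^2}{2}-y(t)+1 .
$$
The right-hand side equals $1-y(0)\ge0$ at $t=0$, and its derivative is $t(y''+g)\ge0$. Thus $w\ge0$ on $\Sigma(t)$. Now $w$ is harmonic in $\Omega(t)$ and tends to $+\infty$ as $y\to-\infty$, so $w\ge0$ everywhere.
\end{proof}

By the transport formula, $Z$ is $C^1$ for $t>0$ and
\begin{equation}\label{Zprime}
tZ'(t)=2\iint_{\Omega(t)}q_+w\dA\ge0 .
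\end{equation}

\subsection{The action inequality}

Since $P\ge0$, the potential is a subsolution of the Hamilton--Jacobi equation of free fall. We use this through the comparison with the action which is familiar from weak KAM theory (see \cite{Fathi}).

\begin{lemm}\label{L:action}
Let $z(t)=(x(t),y(t))$ be a $C^1$ path such that $z(t)\in\overline{\Omega(t)}$ for $t\in[\alpha,\beta]$. Then
\begin{equation}\label{action}
\phi(\beta,z(\beta))-\phi(\alpha,z(\alpha))\le\int_\alpha^\beta\Big(\frac12|z'(t)|^2-gy(t)\Big)\dt .
\end{equation}
Equality holds when $z$ is a surface particle.
\end{lemm}

\begin{proof}
By Bernoulli's equation,
$$
\ddt\phi(t,z(t))=\frac12|z'|^2-gy-\frac12|z'-\nabla\phi|^2-P .
$$
The last two terms are nonpositive, and they vanish along a surface particle.
\end{proof}

A first application is a bound on the troughs at times when gravity is still negligible.

\begin{lemm}\label{L:early}
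If $1\le t\le g^{-1/2}$, then $\max_{[0,t]}b\le C\sqrt t$.
\end{lemm}

\begin{proof}
Let $B=\max_{[0,t]}b$, and choose $s\in[0,t]$ and $x_0\in\xT$ with $\eta(s,x_0)=-B$. We may assume that $B>1$, so that $s>0$. By the maximum principle, $|\phi|\le1$ at time $0$. The point $(x_0,-B)$ belongs to the closure of the fluid domain at all times in $[0,s]$. Applying \eqref{action} to this constant path, we get
$$
\psi(s,x_0)\le1+gBs .
$$
Consider next the surface particle which is at $(x_0,-B)$ at time $s$. Its initial height lies in $[-1,1]$, and \eqref{chord} shows that its height is at most $1+gs^2/8\le2$ on $[0,s]$. The case of equality in \eqref{action} and the Cauchy--Schwarz inequality give
$$
\psi(s,x_0)\ge-1+\frac{(B-1)^2}{2s}-2gs .
$$
Since $gs^2\le1$, we conclude that $(B-1)^2\le4t+2B+4$, which proves the lemma.
\end{proof}

\section{Formation of jets}\label{S:jets}

This section is devoted to Proposition~\ref{P:jets}. We use the virial identity of Alazard and Zuily \cite[Theorem~1.3]{AZ}. It states that, for a regular solution in infinite depth, the function $F(t)=\int_\xT\eta\psi\dx$ satisfies
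\begin{equation}\label{virial}
F'=\frac32\|v\|^2+\frac12\|u\|^2-2E_p=E+\|v\|^2-3E_p .
\end{equation}
(It is stated there for the period $2\pi$, and the general case follows by scaling.) We shall bound $F$ from below and from above in terms of $Z$.

For $0\le s\le g^{-1/2}$, set
$$
\ell(s)=1-\frac{gs^2}{2}\in\Big[\frac12,1\Big],\qquad h=(\eta-\ell)_+,\qquad\Omega_+(s)=\Omega(s)\cap\{y>\ell(s)\}.
$$
Then $q(s,y)=(y-\ell(s))/s$, so that
\begin{equation}\label{Zh}
s^2Z(s)=\iint_{\Omega(s)}(y-\ell(s))_+^2\dA=\frac13\int_\xT h(s,x)^3\dx .
\end{equation}

\subsection{Preliminary estimates}

\begin{lemm}\label{L:prelim}
Let $1\le t\le g^{-1/2}$ and $0\le s\le t$. Then
\begin{align}
|\Omega_+(s)|=\int_\xT h(s,x)\dx&\le C\sqrt t,\label{a}\\
Z(t)+\iint_{\Omega_+(t)}w^2\dA&\le\|v(t)\|^2+Ct^{-3/4}\le C,\label{b}\\
tZ(t)&\le\int_0^t\|v(s)\|^2\ds+Ct^{1/4},\label{c}\\
\|\eta(s)\|_{L^2(\xT)}^2&\le Ct^{5/4}.\label{d}
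\end{align}
\end{lemm}

\begin{proof}
Since $\ell\ge0$ and $\eta$ has mean zero, we have $\int h\dx\le\int\eta_+\dx=\int\eta_-\dx\le b$. So \eqref{a} follows from Lemma~\ref{L:early}. As $gs\le1/t$, we deduce that
\begin{equation}\label{vgs}
\|v+gs\|_{L^2(\Omega_+(s))}\le\|v(s)\|+Ct^{-3/4}.
\end{equation}
In $\Omega_+(t)$ we have $v+gt=q+w$ with $q\ge0$ and $w\ge0$, hence $q^2+w^2\le(v+gt)^2$. Together with \eqref{vgs} and \eqref{energy}, this gives \eqref{b}.

Let $N(s)=\|(y-\ell(s))_+\|$. Then $N(0)=0$, and by the transport formula
$$
(N^2)'=2\iint_{\Omega(s)}(y-\ell)_+(v+gs)\dA\le2N\,\|v+gs\|_{L^2(\Omega_+(s))}.
$$
Therefore
$$
t\sqrt{Z(t)}=N(t)\le\sqrt t\,\Big(\int_0^t\|v(s)\|^2\ds\Big)^{1/2}+Ct^{1/4}.
$$
We obtain \eqref{c} by squaring and using $\|v\|\le2$.

Finally, $Z$ is nondecreasing, so \eqref{Zh} and \eqref{b} give $\int h(s)^3\dx\le Ct^2$. By \eqref{a} and the Cauchy--Schwarz inequality, $\int h(s)^2\dx\le Ct^{5/4}$. Since $-b\le\eta\le1+h$, estimate \eqref{d} follows.
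\end{proof}

\subsection{A differential inequality}

\begin{lemm}\label{L:diff}
For $1\le t\le g^{-1/2}$ and $0<\delta\le1$, there holds
\begin{equation}\label{diff}
2-Z(t)\le\frac{tZ'(t)}{\delta}+C\sqrt\delta+Ct^{-1/8}.
\end{equation}
\end{lemm}

\begin{proof}
\emph{Step 1: lower bound for $F$.} We have $F(0)\ge-1$ and $E\ge1$. By \eqref{d}, $E_p\le Cgt^{5/4}\le Ct^{-3/4}$ on $[0,t]$. Integrating \eqref{virial} and using \eqref{c}, we find that
\begin{equation}\label{Flow}
F(t)\ge t+tZ(t)-Ct^{1/4}.
\end{equation}

\emph{Step 2: upper bound for $F$.} All functions are now evaluated at time $t$. Let $\phi_\infty$ be the limit of $\phi$ as $y\to-\infty$, and write
$$
\psi(x)-\phi_\infty=f(x)+\int_\ell^{\ell+h(x)}v\dy,\qquad
f(x)=\phi(x,-b-1)-\phi_\infty+\int_{-b-1}^{\min(\eta(x),\ell)}v\dy .
$$
By Lemma~\ref{L:deep} and Lemma~\ref{L:early},
$$
\|f\|_{L^2(\xT)}\le1+\sqrt{b+2}\,\|v\|\le Ct^{1/4}.
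$$
Since $\eta$ has mean zero, and $\eta=\ell+h$ wherever $h>0$, we have
$$
F(t)=\int_\xT\eta f\dx+\ell\iint_{\Omega_+}v\dA+\iint_{\Omega_+}hv\dA .
$$
The first term is at most $Ct^{7/8}$ by \eqref{d}, and the second is at most $Ct^{1/4}$ by \eqref{a}. In the third we use $v\le q+w$, together with
$$
\iint_{\Omega_+}hq\dA=\frac1{2t}\int_\xT h^3\dx=\frac32tZ(t).
$$
It remains to estimate the integral of $hw$. By the Cauchy--Schwarz inequality, \eqref{Zh} and \eqref{b}, the region where $0<y-\ell<\delta h$ contributes at most
$$
\Big(\delta\int_\xT h^3\dx\Big)^{1/2}\|w\|_{L^2(\Omega_+)}\le C\sqrt\delta\,t .
$$
In the rest of $\Omega_+$ we have $h\le tq/\delta$. Since $w\ge0$, identity \eqref{Zprime} shows that this region contributes at most $t^2Z'(t)/(2\delta)$. Altogether,
$$
F(t)\le\frac32tZ(t)+\frac{t^2Z'(t)}{2\delta}+C\sqrt\delta\,t+Ct^{7/8}.
$$
Comparing with \eqref{Flow}, we get \eqref{diff}.
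\end{proof}

\subsection{Proof of Proposition~\ref{P:jets}}

Set $\mu=\log(1/g)\ge1$. On the interval $[g^{-1/4},g^{-1/2}]$ the integral of $Z'$ is at most $C$ by \eqref{b}, while the integral of $1/t$ equals $\mu/4$. So this interval contains a time $t$ such that $tZ'(t)\le C/\mu$. We apply \eqref{diff} at this time, with $\delta=\mu^{-2/3}$. Since $t^{-1/8}\le g^{1/32}\le C\mu^{-1/3}$ and $Z$ is nondecreasing, we obtain
$$
Z(t_1)\ge Z(t)\ge2-C\mu^{-1/3}.
$$
On the other hand, \eqref{b} and \eqref{energy} imply that
$$
Z(t_1)+\|u(t_1)\|^2\le2+g+Cg^{3/8}.
$$
These two inequalities prove the proposition.

\section{A horizontal virial identity}\label{S:horizontal}

\subsection{The identity}

The vertical half-line above a surface particle lies in the air. Above the level of this particle, the coordinate $x$ therefore has a continuous determination in the fluid, and it can be used as a multiplier.

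\begin{lemm}\label{L:hor}
Let $J$ be a compact time interval, and let $(X(t),Y(t))$ be a surface particle. Let $\Theta=\Theta(t,y)$ be a $C^1$ function from $J\times\xR$ to $[0,1]$ which vanishes in a neighborhood of $\{(t,y):y\le Y(t)\}$. Assume that, for some continuous function $\gamma$ and all $t\in J$,
$$
|D_t\Theta|\le\gamma(t)\sqrt\Theta\,|v|\quad\text{in }\Omega(t),\qquad M(t):=\iint_{\Omega(t)}\Theta\dA>0 .
$$
Define the mean horizontal velocity and its variance by
$$
U(t)=\frac1{M(t)}\iint_{\Omega(t)}\Theta u\dA,\qquad W(t)=\iint_{\Omega(t)}\Theta\,(u-U)^2\dA .
$$
Then
\begin{equation}\label{hor1}
\int_J\Big(\frac12W+\iint_{\Omega(t)}\Theta P\dA\Big)\dt\le4\max_J\sqrt M+2\int_J\gamma^2\dt,
\end{equation}
and
\begin{equation}\label{hor2}
M|U'|\le2\gamma\sqrt W .
\end{equation}
\end{lemm}

\begin{proof}
Lift $X$ to a continuous real function, and let $\xi(t,x)$ be the representative of $x$ in $[X(t),X(t)+\lambda)$. By assumption, $\Theta$ vanishes near every point of the closed fluid domain at which $\xi$ is discontinuous. Elsewhere, $D_t\xi=u$ and $\partial_x\xi=1$.

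We apply \eqref{Euler} and integrate the pressure terms by parts, recalling that $P=0$ on $\Sigma(t)$ and that $\Theta$ does not depend on $x$. With all integrals taken over $\Omega(t)$, this gives
\begin{align*}
\ddt\iint\Theta&=\iint D_t\Theta,&
\ddt\iint\Theta\xi&=\iint\xi\,D_t\Theta+MU,\\
\ddt\iint\Theta u&=\iint u\,D_t\Theta,&
\ddt\iint\Theta\xi u&=\iint\xi u\,D_t\Theta+\iint\Theta\,(u^2+P).
\end{align*}
Set $\bar\xi=M^{-1}\iint\Theta\xi$ and
$$
H=\iint\Theta\,(\xi-\bar\xi)(u-U)=\iint\Theta\xi u-M\bar\xi U .
$$
The four identities above yield $MU'=\iint(u-U)D_t\Theta$, as well as the virial identity
\begin{equation}\label{Hprime}
H'=W+\iint\Theta P+\iint(\xi-\bar\xi)(u-U)D_t\Theta .
\end{equation}
Now
$$
\iint|u-U|\,|D_t\Theta|\le\gamma\|v\|\sqrt W\le2\gamma\sqrt W,
$$
which proves \eqref{hor2}. Since $|\xi-\bar\xi|\le\lambda\le1$, the last term in \eqref{Hprime} is bounded in absolute value by $2\gamma\sqrt W\le W/2+2\gamma^2$. Moreover $W\le\|u\|^2\le4$, so $|H|\le\sqrt{MW}\le2\sqrt M$. We obtain \eqref{hor1} by integrating \eqref{Hprime} over $J$.
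\end{proof}

\subsection{Proof of Proposition~\ref{P:trough}}

Let $D=Kt^{2/3}$ with $K\ge1$, and assume that $b(t)\ge4D$. We show that this is impossible if $K$ is a large absolute constant. Since $t\ge g^{-3/4}$, we have
\begin{equation}\label{gD}
gt^{4/3}\ge1,\qquad gD^2\ge K^2,\qquad D\ge1 .
\end{equation}

\emph{Step 1: the pressure is small next to a deep trough.} Set
$$
\tau=\min\Big(\frac t4,\frac D{gt}\Big),\qquad J=[t-\tau,t].
$$
Let $(X,Y)$ be a surface particle with $Y(t)=-b(t)$. By \eqref{chord},
$$
Y(s)\le\frac14-3D+\frac D2<-2D\qquad\text{for }s\in J .
$$
Fix $\chi\in C_0^\infty((-2,-1))$ with $0\le\chi\le1$ and $\int\chi^2=1/2$, and take $\Theta(y)=\chi(y/D)^2$. Then $M\le D$, and $M>0$ because $\max_x\eta\ge0$. So Lemma~\ref{L:hor} applies with $\gamma=C/D\le C$, and gives
\begin{equation}\label{Psmall}
\int_J\iint_{\Omega(s)}\Theta P\dA\ds\le4\sqrt D+C\tau .
\end{equation}

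\emph{Step 2: the pressure must carry the weight of the fluid above.} Let $f(y)=\int_{-\infty}^y\Theta$. Then $0\le f\le D/2$, with $f=0$ for $y\le-2D$ and $f=D/2$ for $y\ge-D$. By \eqref{Euler} and an integration by parts,
\begin{equation}\label{vert}
\frac{\mathrm d}{\mathrm ds}\iint_{\Omega(s)}fv\dA=\iint_{\Omega(s)}\Theta\,(v^2+P)\dA-g\iint_{\Omega(s)}f\dA .
\end{equation}
Since $\eta$ has mean zero,
$$
\iint_{\Omega(s)}f\dA\ge\frac D2\int_\xT(\eta+D)_+\dx\ge\frac{D^2}2 .
$$
By \eqref{energy} and \eqref{gD}, the area of $\Omega(s)\cap\{y>-2D\}$ is at most $2D+2g^{-1/2}\le4D$. Hence $|\iint fv\dA|\le2D^{3/2}$. Integrating \eqref{vert} over $J$ and using \eqref{Psmall}, we get
$$
\frac12gD^2\tau\le C\tau+8D^{3/2}.
$$
If $K$ is large, the term $C\tau$ is absorbed by the left-hand side thanks to \eqref{gD}, and we find that $g\tau\sqrt D\le32$. However,
$$
g\tau\sqrt D=\min\Big(\frac{\sqrt K}{4}\,gt^{4/3},\,K^{3/2}\Big)\ge\frac{\sqrt K}4 .
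$$
This is a contradiction for $K$ large, and the proposition is proved.

\section{Proof of the breaking theorem}\label{S:proof}

Assume that there is a regular solution on $[0,+\infty)$ satisfying \eqref{N}. In this section, ``$g$ small'' means smaller than an absolute constant. Recall that $t_1=g^{-1/2}$.

\subsection{Selection of a jet}

We have no upper bound for the speed of the jets, so we begin by selecting a suitable scale of speeds. Fix a smooth nondecreasing function $\zeta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,+\infty)$. For integers $j\ge0$, set
$$
\sigma_j=2^jg^{1/6},\qquad
M_j=\iint_{\Omega(t_1)}\zeta(q/\sigma_j)^2\dA,\qquad
I_j=\iint_{\Omega(t_1)}\zeta(q/\sigma_j)^2\,u\dA .
$$

\begin{lemm}\label{L:select}
For $g$ small, there exists $j\ge0$ such that
\begin{equation}\label{select}
\sigma_j^2M_j\ge100\,\sigma_j|I_j|+\frac1{64(j+1)^2}.
\end{equation}
\end{lemm}

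\begin{proof}
If $q\ge2\sigma_0$, there is $j\ge0$ with $2\sigma_j\le q<4\sigma_j$, and then $\sigma_j^2\zeta(q/\sigma_j)^2\ge q^2/16$. By \eqref{a}, the region where $0<q<2\sigma_0$ contributes at most $C\sigma_0^2\sqrt{t_1}=Cg^{1/12}$ to $Z(t_1)$. Hence, by Proposition~\ref{P:jets},
$$
\sum_{j\ge0}\sigma_j^2M_j\ge\frac{Z(t_1)-Cg^{1/12}}{16}\ge\frac1{16}
$$
for $g$ small. Next, $\sum_j\sigma_j\zeta(q/\sigma_j)^2\le2q_+$. Using Proposition~\ref{P:jets} again, we get
$$
\sum_{j\ge0}\sigma_j|I_j|\le2\sqrt{Z(t_1)}\,\|u(t_1)\|\le C\big(\log(1/g)\big)^{-1/6}.
$$
Since $\sum_j(j+1)^{-2}<2$, the sum over $j$ of the right-hand sides of \eqref{select} is less than $1/16$ for $g$ small. So \eqref{select} cannot fail for every $j$.
\end{proof}

We fix such an index $j$ and set
$$
\sigma=\sigma_j,\qquad T=\frac\sigma g .
$$
Then $T\ge g^{-5/6}$, so that for $g$ small
\begin{equation}\label{scales}
\frac T2\ge g^{-3/4}\ge t_1,\qquad \sigma T\ge\sigma t_1=2^jg^{-1/3}\ge1 .
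\end{equation}
Since $gt\le\sigma$ for $t\le T$, the definition \eqref{defq} of $q$ shows that
\begin{equation}\label{high}
y\ge1+\frac{\sigma t}2\qquad\text{whenever }0<t\le T\text{ and }q(t,y)\ge\sigma .
\end{equation}

\subsection{The jet moves slowly in the horizontal direction}

\begin{lemm}\label{L:particle}
For $g$ small, there is a fluid particle $(x_*(t),y_*(t))$ such that
$$
y_*(t)\ge\frac{\sigma t}2\quad\text{for }t\in[t_1,T],\qquad\int_{t_1}^Tx_*'(t)^2\dt\le\frac{\sigma^2T}{1000}.
$$
\end{lemm}

\begin{proof}
\emph{Step 1.} We check that Lemma~\ref{L:hor} applies on $J=[t_1,T]$ with $\Theta=\zeta(q/\sigma)^2$. Let $(X,Y)$ be a surface particle with $Y(T)\le0$. By Lemma~\ref{L:mono},
$$
q(t,y)\le q(t,Y(t))\le q(T,Y(T))\le\frac{gT}2=\frac\sigma2\qquad\text{for }t\in J,\ y\le Y(t).
$$
So $\Theta$ vanishes near $\{y\le Y(t)\}$. On the support of $\Theta$ we have $q\ge\sigma\ge gt$, hence $0\le w\le v$. Since $D_tq=w/t$, it follows that
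$$
0\le D_t\Theta\le\gamma(t)\sqrt\Theta\,|v|\qquad\text{with}\quad\gamma(t)=\frac C{\sigma t}.
$$
In particular $M$ is nondecreasing, and \eqref{select} gives
\begin{equation}\label{Mlow}
M(t)\ge M(t_1)\ge\frac1{64(j+1)^2\sigma^2},\qquad|U(t_1)|\le\frac\sigma{100}.
\end{equation}
To bound $M$ from above, observe that $\|(y-1)_+\|^2$ vanishes at time $0$, and that its derivative is $2\iint(y-1)_+v\dA\le4\|(y-1)_+\|$. Thus $\|(y-1)_+\|\le2t$, and \eqref{high} implies that $M\le16/\sigma^2$ on $J$.

\emph{Step 2.} We have $\int_J\gamma^2\dt\le C/(\sigma^2t_1)$. Since $P\ge0$ and $\sigma t_1\ge1$, estimate \eqref{hor1} yields
\begin{equation}\label{Wsmall}
\int_JW\dt\le\frac C\sigma .
\end{equation}
Then \eqref{hor2}, \eqref{Mlow} and the Cauchy--Schwarz inequality give
$$
\int_J|U'|\dt\le C(j+1)^2\sigma^2\Big(\frac1{\sigma^2t_1}\Big)^{1/2}\Big(\frac1\sigma\Big)^{1/2}
=C\sigma\,\frac{(j+1)^2}{\sqrt{\sigma t_1}}\le C\sigma g^{1/6}.
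$$
In the last inequality we used \eqref{scales} and the boundedness of $(j+1)^22^{-j/2}$. Therefore $|U|\le\sigma/50$ on $J$ for $g$ small.

\emph{Step 3.} For $a\in\Omega(t_1)$, let $(x_a(t),y_a(t))$ be the particle which is at $a$ at time $t_1$. The flow preserves area and $\Theta$ is nondecreasing along particle paths. So \eqref{Wsmall} implies that
$$
\int_{\Omega(t_1)}\Theta(t_1,y_a(t_1))\Big(\int_J(x_a'-U)^2\dt\Big)\,\mathrm da\le\int_JW\dt\le\frac C\sigma .
$$
By \eqref{Mlow}, there is a point $a$ such that $\Theta(t_1,y_a(t_1))>0$ and
$$
\int_J(x_a'-U)^2\dt\le C(j+1)^2\sigma\le Cg^{1/3}\sigma^2T,
$$
where we used \eqref{scales} again. For this particle and for $g$ small,
$$
\int_J(x_a')^2\dt\le\frac{2\sigma^2T}{2500}+Cg^{1/3}\sigma^2T\le\frac{\sigma^2T}{1000}.
$$
Finally, $q\ge\sigma$ along this particle at time $t_1$, hence at all later times. The lower bound on its height follows from \eqref{high}.
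\end{proof}

\subsection{A path of negative action}

Set $D=1+\max\big(b(T/2),b(T)\big)$. By \eqref{scales} and Proposition~\ref{P:trough},
\begin{equation}\label{Dbound}
D\le CT^{2/3}.
\end{equation}
Consider the path $z(t)=(x_*(t),y(t))$, defined for $T/2\le t\le T$ by
$$
y(t)=-D+\frac g2\Big(t-\frac T2\Big)(T-t).
$$
We have $y(t)\le gT^2/32=\sigma T/32\le y_*(t)$. Thus $z(t)$ lies vertically below a fluid particle. Since the free surface is a graph, $z(t)$ belongs to $\Omega(t)$.

With $\tau=T/2$, a direct computation gives
$$
\int_{T/2}^T\Big(\frac12(y')^2-gy\Big)\dt=gD\tau-\frac{g^2\tau^3}{24}=\frac{\sigma D}2-\frac{\sigma^2T}{192}.
$$
By Lemmas~\ref{L:action} and~\ref{L:particle}, we deduce that
$$
\phi(T,z(T))-\phi(T/2,z(T/2))\le\frac{\sigma^2T}{2000}+\frac{\sigma D}2-\frac{\sigma^2T}{192}\le\frac{\sigma D}2-\frac{\sigma^2T}{250}.
$$
On the other hand, both endpoints of the path lie at least one unit below the lowest trough. By Lemma~\ref{L:deep}, the left-hand side is therefore at least $-2-4\sqrt D$. In view of \eqref{Dbound}, we obtain
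$$
\sigma^2T\le C\sigma T^{2/3}+CT^{1/3}.
$$
In other words, the number $\rho=\sigma T^{1/3}$ satisfies $\rho^2\le C\rho+C$, and so $\rho\le C$. But $\sigma\ge g^{1/6}$, whence
$$
\rho=\sigma^{4/3}g^{-1/3}\ge g^{-1/9}.
$$
This is a contradiction for $g$ small. The proof of Theorem~\ref{T:main} is complete.

\appendix

\section{The potential at large depth}

We prove here the bounds on the potential used in Sections~\ref{S:jets} and~\ref{S:proof}. The second one rests on the conservation of $\int\psi\dx$, which is classical (see Benjamin and Olver~\cite{BO}).

\begin{lemm}\label{L:deep}
Consider a regular solution satisfying \eqref{N}. Then $\phi(t,x,y)$ has a limit $\phi_\infty(t)$ as $y\to-\infty$, and
$$
|\phi(t,x,y)-\phi_\infty(t)|\le1\quad\text{for }y\le-b(t)-1,\qquad
\Big|\phi_\infty(t)-\int_\xT\psi_0\dx\Big|\le2\sqrt{b(t)} .
$$
\end{lemm}

\begin{proof}
In the half-cylinder $\{y<-b\}$, the function $\phi$ is harmonic and has finite energy. Hence
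$$
\phi=\phi_\infty+\sum_kc_k\,e^{|k|(y+b)}e^{ikx},\qquad\sum_k|k|\,|c_k|^2\le\|\nabla\phi\|^2\le4,
$$
where $k$ ranges over the nonzero integer multiples of $2\pi/\lambda$. Since $\lambda\le1$, we have $\sum_k|k|^{-1}e^{-2|k|}\le1/4$. The first bound follows from the Cauchy--Schwarz inequality.

Let $R$ be larger than the maximum of $b$ on a given compact time interval. Then
\begin{equation}\label{mom}
\int_\xT\psi\dx-\phi_\infty=\iint_{\Omega(t)\cap\{y>-R\}}v\dA .
\end{equation}
The domain of integration has area $R$. By Euler's equations, the time derivative of the right-hand side of \eqref{mom} is
$$
\int_\xT(v^2+P)(t,x,-R)\dx-gR .
$$
Averaging Bernoulli's equation on the line $y=-R$, we also have
$$
\phi_\infty'=gR-\int_\xT\Big(\frac12|\nabla\phi|^2+P\Big)(t,x,-R)\dx .
$$
Adding these two expressions, we find that
$$
\ddt\int_\xT\psi\dx=\frac12\int_\xT(v^2-u^2)(t,x,-R)\dx,
$$
which vanishes by the Fourier expansion of $\phi$. Finally, at a fixed time, \eqref{mom} also holds with $R=b(t)$. Its right-hand side is then at most $\sqrt{b(t)}\,\|v\|\le2\sqrt{b(t)}$ in absolute value.
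\end{proof}

\end{document}
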